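\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{que}{Question}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\al}{\alpha}
\newcommand{\ph}{\varphi}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{A question of Norton--Sullivan in the analytic Diophantine case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Norton and Sullivan asked whether smoothness forces a semi-conjugacy from a diffeomorphism of $\T^2$ to a minimal translation to be a conjugacy. Wang and Yang gave a real-analytic, conservative and minimal counter-example with Liouville rotation vector, and asked what happens for Diophantine vectors. We construct such a counter-example with badly approximable rotation vector. It is a composition of two trigonometric shears. On $\T^d$, $d\geq3$, we obtain examples whose rotation vector is Diophantine with every exponent larger than $d$.
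\end{abstract}
\maketitle

\section{Introduction}

By Poincar\'e's theory, an orientation-preserving circle homeomorphism without periodic points has an irrational rotation as a factor. Denjoy \cite{D} showed that the factor map is injective for $C^2$ diffeomorphisms. If the diffeomorphism is analytic and its rotation number is Diophantine, then the conjugacy is analytic, by the work of Herman and Yoccoz \cite{H,Y}.

On $\T^2$, McSwiggen \cite{McS} found diffeomorphisms of class $C^r$, $2<r<3$, which are semi-conjugate to a minimal translation and have a wandering domain. Norton and Sullivan \cite{NS} then raised the following problem. We write $T_\rho$ for the translation by $\rho$.

\begin{que}[Norton--Sullivan]\label{q1}
Let $f$ be a diffeomorphism of $\T^2$ with $hf=T_\rho h$, where $T_\rho$ is minimal and $h$ is continuous and homotopic to the identity. Does some natural condition on $f$, such as smoothness, imply that $h$ is a homeomorphism?
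\end{que}

Wang and Zhang \cite{WZ} showed that $C^\infty$ smoothness is not enough, and Wang and Yang \cite{WY} showed that analyticity is not enough. Their examples exist on every $\T^d$, $d\geq 2$, and are volume-preserving and minimal. They come from the Anosov--Katok method and have Liouville rotation vectors; see \cite{CWZ} for recent related constructions. For Diophantine $\rho$, KAM theory excludes counter-examples near $T_\rho$ (see \cite{Kara}). This led Wang and Yang to ask whether Question \ref{q1} has a positive answer for Diophantine $\rho$ \cite[Question 2]{WY}. We show that it does not, and we keep all the properties of their example.

\begin{thm}\label{main}
Let $d\geq2$. There exist $\rho\in\R^d$ and a real-analytic, volume-preserving, minimal diffeomorphism $f$ of $\T^d$ such that:
\begin{enumerate}
\item $f$ is semi-conjugate to $T_\rho$ by a map homotopic to the identity;
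\item $f$ is not topologically conjugate to any translation;
\item $\rho$ is badly approximable if $d=2$, and Diophantine with every exponent $\tau>d$ if $d\geq3$.
\end{enumerate}
The vectors $\rho$ which occur are dense in $\T^d$.
\end{thm}

By Dirichlet's theorem no vector has exponent smaller than $d$. Thus on $\T^2$ even the optimal Diophantine exponent does not force $h$ to be injective.

The examples lie in an explicit family. Write $\{\cdot\}$ for the fractional part, and consider the following variant of the Jacobi--Perron algorithm:
\begin{equation}\label{JP}
(\al_{n+1},\beta_{n+1})=\Big(\Big\{\frac{\beta_n}{\al_n}\Big\},\Big\{\frac{2\beta_n-1}{\al_n}\Big\}\Big).
\end{equation}
Given $\eta,\varepsilon>0$, we call $(\al_0,\beta_0)$ \emph{admissible} if $0<\al_0<\varepsilon$ and
\[
|\beta_n-\tfrac15|\leq\eta,\qquad \al_n/4\leq\al_{n+1}\leq\al_n/2\qquad\text{for all }n\geq0.
\]

\begin{thm}\label{harper}
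There are constants $B,\eta,\varepsilon>0$ such that for every admissible $(\al,\beta)$ there is $a\in\R$ for which the map
\begin{equation}\label{KH}
f(x,y)=(X,\;y+\beta+a\sin2\pi X),\qquad X=x+\al+2B\al^{3/2}\sin2\pi y,
\end{equation}
is minimal on $\T^2$ and is semi-conjugate to $T_{(\al,\beta)}$ by a non-injective map homotopic to the identity.
\end{thm}

The map \eqref{KH} is a kicked Harper map (see \cite{JKT}) with a drift. In place of the Anosov--Katok method we use renormalization. As $x$ moves slowly around the circle, the speed $\beta+a\sin2\pi x$ of $y$ crosses the resonances $\frac12$ and $0$. Each of them contributes one shear to the return map, which is again close to the form \eqref{KH}. For a suitable $a$ this can be repeated forever. The successive changes of coordinates are contractions, which gives minimality. Their linear models contract by a factor close to $\frac15$, which gives the semi-conjugacy. At some places the actual factor is only $\frac12$, which destroys injectivity.

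Several ingredients are borrowed. Renormalization by changing the generators of an abelian action is classical on the circle \cite{Y} and is used for pseudo-rotations in \cite{BZ}. Following two resonances from scale to scale is the idea of Escande and Doveil \cite{ED}; see \cite{MMS} for an approximate scheme with three frequencies. The stationary phase formula for passage through a resonance is well known (see \cite{NSu}); we prove the complex version that we need. The arithmetic part adapts the counting and Cantor set method of Badziahin, Pollington and Velani \cite{BPV}.

Admissibility is a strong restriction. Our method does not reach the exponent $d$ when $d\geq3$, and it does not answer the following question.

\begin{que}
Is every, or almost every, Diophantine $\rho$ realized by a real-analytic, volume-preserving, minimal diffeomorphism satisfying (1) and (2) of Theorem \ref{main}?
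\end{que}

Section 2 contains definitions and two general lemmas. In Section 3 we carry out one step of the renormalization. The theorems are proved in Section 4.

\section{Preliminaries}

We write $e(x)=e^{2\pi ix}$, and $E_1,E_2$ for the translations by $(1,0)$ and $(0,1)$.

\subsection{Diophantine vectors and semi-conjugation}
A vector $\rho\in\R^d$ is \emph{Diophantine with exponent $\tau$} if there is $c>0$ such that $\dist(k\cdot\rho,\Z)\geq c|k|^{-\tau}$ for all $k\in\Z^d\setminus\{0\}$. It is \emph{badly approximable} if this holds with $\tau=d$. The first part of the next lemma is standard; compare \cite[Proposition A]{J}.

\begin{lem}\label{semi}
Let $f$ be a minimal homeomorphism of $\T^d$ homotopic to the identity, with lift $g$.
\begin{enumerate}
\item If $g^k(z)-z-k\rho$ is bounded for $z\in\R^d$ and $k\geq0$, then $hf=T_\rho h$ for some continuous $h$ homotopic to the identity.
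\item If $f$ is conjugate to a translation, then every such $h$ is a homeomorphism.
\end{enumerate}
\end{lem}
\begin{proof}
Over a minimal homeomorphism of a compact metric space, a continuous function with bounded Birkhoff sums is a continuous coboundary \cite{GH}. Applying this to $g-\Id-\rho$ gives (1). If $f=HT_\omega H^{-1}$, then $hH$ intertwines $T_\omega$ and $T_\rho$. The continuous eigenfunctions of the minimal translation $T_\omega$ are multiples of characters, so $hH$ is affine. Being homotopic to $H$, it is invertible.
\end{proof}

\subsection{Generating functions and flux}
We consider area-preserving maps $g(x,y)=(X,Y)$ given by
\begin{equation}\label{gen}
X=x+\al+W_y(X,y),\qquad Y=y+\ph(X)-W_x(X,y).
\end{equation}
Here $\ph$ and $W$ are $1$-periodic in each variable, $\int_0^1W\,dy=0$, and $W_x,W_y$ are the partial derivatives. Put $\Phi(x)=\int_0^x\ph$ and $\beta=\Phi(1)$. We call $(\al,\beta)$ the \emph{flux} of $g$.

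\begin{lem}\label{flux}
Every abelian group of diffeomorphisms of $\R^2$ preserving $dx\wedge dy$ carries a real alternating bi-additive form $\langle\cdot,\cdot\rangle$ with the following properties. If a diffeomorphism $\Lambda$ has constant Jacobian $j$, then $\langle\Lambda^{-1}\gamma\Lambda,\Lambda^{-1}\gamma'\Lambda\rangle=\langle\gamma,\gamma'\rangle/j$. For $g$ as in \eqref{gen},
\[
\langle E_1,E_2\rangle=1,\qquad\langle g,E_2\rangle=\al,\qquad\langle E_1,g\rangle=\beta .
\]
\end{lem}
\begin{proof}
Let $\lambda$ be a primitive of $dx\wedge dy$, choose $S_\gamma$ with $dS_\gamma=\gamma^*\lambda-\lambda$, and put
\[
\langle\gamma,\gamma'\rangle=(S_\gamma\circ\gamma'-S_\gamma)-(S_{\gamma'}\circ\gamma-S_{\gamma'}).
\]
By commutativity this function is constant and does not depend on the choices. The rule for conjugation follows. Additivity follows by taking $S_{\gamma_1\gamma_2}=S_{\gamma_1}\circ\gamma_2+S_{\gamma_2}$. For $\lambda=x\,dy$ we can take $S_{E_1}=y$, $S_{E_2}=0$ and $S_g=\al y+W(X,y)-\Phi(X)+X(Y-y)$, which gives the three values.
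\end{proof}

\subsection{Good families}
The constants $B\geq2$ and $0<\eta\leq10^{-3}$ will be fixed in Lemma \ref{select}. For small $\al>0$ define $R=R(\al)$ by
\[
e^{2\pi R}=\al^{-3/2}.
\]

\begin{defn}
Let $|\beta-\frac15|\leq\eta$. A \emph{good family} $(g_s)$ with flux $(\al,\beta)$ is given by data $\ph_s,W_s$ as in \eqref{gen}, all with this flux. They are holomorphic in $|s|<1$, $|\im x|<1$, $|\im y|<R$ and real for real arguments, and on this domain
\begin{gather}
|\ph_s(x)-\beta-a(s)\sin2\pi x-c(s)\cos2\pi x|\leq\eta,\label{G1}\\
|\partial_yW_s(x,y)-\al^{3/2}\big(b_+(s)e(y)+b_-(s)e(-y)\big)|\leq\eta.\label{G2}
\end{gather}
The functions $a,c,b_\pm$ are holomorphic. For real $s$, $a$ and $c$ are real and $b_-=\overline{b_+}$. Finally,
\[
|a|,|c|\leq2,\quad a(0)=\tfrac13,\quad c(0)=0,\quad a'(0)=1,\quad |b_\pm|\leq B^3,\quad B\leq|b_+(0)|\leq2B.
\]
\end{defn}

Put $\zeta_\pm=\al^{3/2}e(\pm y)$ and $|\zeta|=\max|\zeta_\pm|$. By \eqref{G2}, the Fourier series of $W_y$ has the form $\sum_\pm\sum_{m\geq1}w_{\pm m}(x)\zeta_\pm^m$, with $|w_{\pm1}-b_\pm|\leq\eta$ and $|w_{\pm m}|\leq\eta$ for $m\geq2$. Hence, for $|\im x|\leq\frac12$ and $|\im y|\leq0.6R$,
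\begin{equation}\label{four}
W_y=\sum_\pm(w_{\pm1}\zeta_\pm+w_{\pm2}\zeta_\pm^2)+O(|\zeta|^3),\qquad
W_x=\sum_\pm\frac{\pm w_{\pm1}'}{2\pi i}\zeta_\pm+O(|\zeta|^2).
\end{equation}
For small $\al$, \eqref{gen} therefore defines a holomorphic map $g_s$ on $|\im x|<\frac14$, $|\im y|<0.6R$. For real $s$ it is a diffeomorphism of $\R^2$ with $X-x=\al+O(\al^{3/2})$.

\section{A crucial lemma}

Let $\mathcal S=[0.005,1.005)\times\R$.

\begin{lem}\label{crucial}
There are $B$ and $\eta$ such that the following holds for all small $\varepsilon$. Let $(\al,\beta)$ be admissible, let $(\tilde\al,\tilde\beta)$ be its image under \eqref{JP}, and let $(g_s)$ be a good family with flux $(\al,\beta)$. Then there are a good family $(\tilde g_s)$ with flux $(\tilde\al,\tilde\beta)$ and an affine map $\iota:(-1,1)\to[-\frac12,\frac12]$ with the following property. For each $s\in(-1,1)$ there is an analytic diffeomorphism $\Lambda:(u,v)\mapsto(x,y)$ of $\R^2$ such that, with $g,\ph,\Phi$ taken at the parameter $\iota(s)$ and $t=v-2u$:
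\begin{enumerate}
\item $\Lambda^{-1}g\Lambda=E_2$, $\Lambda^{-1}E_2\Lambda=E_1E_2^2$ and $\Lambda^{-1}E_1^{-1}\Lambda=T_{\mathbf n}\,\tilde g_s$, where
\[
\mathbf n=\big(\beta/\al-\tilde\al,\ (2\beta-1)/\al-\tilde\beta\big)\in\Z^2;
\]
\item on $\Lambda^{-1}(\mathcal S)$ we have $0.004\leq\al t\leq1.006$;
\item for $0.001\leq\al t\leq1.009$,
\begin{gather}
x=\al t+O(\al),\qquad y=u+\Phi(\al t)/\al+O(1),\label{C0}\\
\partial_ux,\ \partial_vx=O(\al),\qquad\partial_uy=O(1),\qquad|\partial_vy|\leq0.6;\label{C1}
\end{gather}
\item $|\ph(x)-\frac15-\frac13\sin2\pi x|\leq3\eta$ on $\R$.
\end{enumerate}
The implied constants are absolute.
\end{lem}

In this section we work with complex parameters $s=\al\sigma$, $|\sigma|\leq S$, where $S$ is fixed. We drop the index $s$, so that $\ph=\ph_0+O(\al)$, with $\ph_0$ real on $\R$. The symbols $O$ and $o$ refer to $\al\to0$. They are uniform over good families and over $\sigma$, but may depend on $B,\eta,S$ and the constants $A$ below.

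We use the chart
\[
\chi(x,y)=(u,t)=\big(y-\Phi(x)/\al-\ph(x)/2,\ x/\al\big),\qquad\text{and put }v=2u+t.
\]
It has constant Jacobian. It turns $E_2$ into $(u,t)\mapsto(u+1,t)$, and $E_1^{-1}$ into $(u,t)\mapsto(u+\beta/\al,t-1/\al)$.

Let $\Psi$ be a bounded holomorphic function and $\psi=\Psi'$. If $X=x+\al+\delta$ with $|\delta|\leq\al$, Taylor's formula gives
\begin{equation}\label{taylor}
\big[\Psi/\al+\psi/2\big]_x^X=\psi(X)+\psi(x)\delta/\al+O(|\delta|+\al^2).
\end{equation}

\subsection{Passage through a resonance}
Let $\Delta$ be a fixed compact interval. Let $\Psi,\Psi_0,p_\pm$ be holomorphic and $O(1)$ on a fixed complex neighbourhood of $\Delta$, with $\Psi=\Psi_0+O(\al)$ and $\Psi_0$ real on $\Delta$. Put $\psi=\Psi'$ and $\psi_0=\Psi_0'$. We assume that $\psi_0$ has two zeros in $\Delta$, at a distance bounded below from each other. We also assume that on $\Delta$ the function $|\psi_0|$ is at most $\frac34$ and at least a fixed multiple of the distance to these zeros.

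\begin{lem}\label{passage}
Let $\mu>0$, let $(x_j,\theta_j)_{0\leq j\leq J}$ be points of $\C^2$ with $\dist(x_j,\Delta)\leq3\al R$, and put
\[
z_j^\pm=\mu\, e(\pm\theta_j),\qquad I_j=\theta_j-\Psi(x_j)/\al-\psi(x_j)/2.
\]
Suppose that $z_j^\pm=O(\al^{9/8})$, that $\mu e^{2\pi|\im I_0|}=O(\al^{3/2})$, and that
\begin{equation}\label{rec}
x_{j+1}=x_j+\al+\sum_\pm p_\pm(x_j)z_j^\pm+o(\al^2),\qquad\theta_{j+1}=\theta_j+\psi(x_{j+1})+o(\al).
\end{equation}
Then $I_j=I_0+o(1)$ and $x_j=x_0+j\al+O(\al)$. If both zeros $x_*$ of $\psi_0$ lie between $\re x_0$ and $\re x_J$, at a distance bounded below from them, then
\begin{equation}\label{jump}
\frac{x_J-x_0}{\al}-J=\frac{\mu}{\al^{3/2}}\sum_{x_*,\pm}\frac{p_\pm(x_*)}{|\psi_0'(x_*)|^{1/2}}\,
e\Big(\pm\Big(I_0+\frac{\Psi(x_*)}\al+\frac{\sgn\psi_0'(x_*)}8\Big)\Big)+o(1).
\end{equation}
\end{lem}
\begin{proof}
Each step increases $x_j$ by $\al(1+o(1))$, so $J=O(1/\al)$. Also $z_{j+1}^\pm=z_j^\pm e(\pm\psi(x_j))(1+O(\al))$. Put
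\[
P_j=\sum_\pm p_\pm(x_j)z_j^\pm,\qquad\Omega_j=\sum_\pm\frac{p_\pm(x_j)z_j^\pm}{e(\pm\psi(x_j))-1}.
\]
By \eqref{taylor}, $I_{j+1}-I_j=-\psi(x_j)P_j/\al+o(\al)$. The functions $\psi/(e(\pm\psi)-1)$ are holomorphic and bounded near $\Delta$. So $\psi(x_j)\Omega_j$ is always defined, is $O(\al^{9/8})$, and has increment $\psi(x_j)P_j+O(\al^{17/8})$. Thus $I_j+\psi(x_j)\Omega_j/\al$ has increments $o(\al)$, and $I_j=I_0+o(1)$.

It remains to estimate $\al^{-1}\sum P_j$. Let $d_j$ be the distance from $\re x_j$ to the zeros. If $d_j\leq1/R$, then $\im\Psi(x_j)=O(\al)$, and therefore $z_j^\pm=O(\al^{3/2})$. Fix $K\geq1$. If $d_j\geq K\sqrt\al$, then
\[
\Omega_j=O(|z_j|/d_j),\qquad\Omega_{j+1}-\Omega_j=P_j+O(\al|z_j|/d_j^2),\qquad\text{where }|z_j|=\max|z_j^\pm|.
\]
Over any run of consecutive such indices we obtain
\[
\al^{-1}\sum P_j=O\Big(\max\frac{|z_j|}{\al d_j}+\sum\frac{|z_j|}{d_j^2}\Big)=O(1/K)+O(\al^{1/8}R^2),
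\]
with constants independent of $K$. The two terms come from $d_j\leq1/R$ and from $d_j>1/R$. There are $O(K/\sqrt\al)$ other indices, and for them $P_j/\al=O(\sqrt\al)$. Taking $K=1$ gives $x_j=x_0+j\al+O(\al)$.

For these other indices write $x_j=x_*+\sqrt\al\,\xi_j$. Then $\im\xi_j=o(1)$, $\xi_{j+1}-\xi_j=\sqrt\al(1+o(1))$, and
\[
\theta_j=I_0+\Psi(x_*)/\al+\psi_0'(x_*)\xi_j^2/2+o(1).
\]
Their contribution is therefore a Riemann sum over $[-K,K]$. For real $\lambda\neq0$ we have $\int_\R e(\lambda\xi^2/2)\,d\xi=|\lambda|^{-1/2}e(\frac18\sgn\lambda)$. Letting $\al\to0$ and then $K\to\infty$ gives \eqref{jump}.
\end{proof}

\subsection{One turn around the torus}

\begin{lem}\label{turn}
Let $\eta$ be small and fix $A>0$. Let $(x_0,y_0)=\chi^{-1}(u,t)$ with $|\im u|\leq A$, $|\re t|\leq2$, $|\im t|\leq R+A$. Then $(x_j,y_j)=g^j(x_0,y_0)$ is defined for $0\leq j\leq1.01/\al$. If $|\im t|\leq R/2$, then
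\begin{equation}\label{orbit}
x_j=\al(t+j)+O(\al),\qquad y_j=u+\Phi(\al(t+j))/\al+O(1).
\end{equation}
In all cases, put $j_*=\lfloor1/\al\rfloor$, $(u_*,t_*+j_*)=\chi(x_{j_*},y_{j_*})$ and $v_*=2u_*+t_*$. Then
\begin{equation}\label{return}
u_*=u+G(v)+o(1),\qquad v_*=v+F(u_*)+o(1),
\end{equation}
where $F(u)=\sum_\pm\cA_\pm(\sigma)e(\pm u)$ and $G(v)=\al^{3/2}\sum_\pm\cB_\pm(\sigma)e(\pm v)$. Here
\[
\cB_+(\sigma)=c_1e(\nu_1\sigma)+c_2e(\nu_2\sigma),\qquad\cA_+(\sigma)=c_3e(\nu_3\sigma)+c_4e(\nu_4\sigma),
\]
and $\cA_-(\sigma)=\overline{\cA_+(\bar\sigma)}$, $\cB_-(\sigma)=\overline{\cB_+(\bar\sigma)}$. The $c_i,\nu_i$ depend only on the family, and the $\nu_i$ are real and bounded by an absolute constant. With $b=|b_+(0)|$ and absolute constants $\gamma_0,\gamma_1>0$, the equalities
\begin{equation}\label{ideal}
|c_1|=|c_2|=\gamma_1b^2,\quad|c_3|=|c_4|=\gamma_0b,\quad\nu_2-\nu_1=\frac{\sqrt{19}}{5\pi},\quad\nu_4-\nu_3=-\frac4{5\pi}
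\end{equation}
hold up to errors at most $C(B)\eta$.
\end{lem}
\begin{proof}
\emph{First half of the turn.} Let $j_1=\lfloor1/(2\al)\rfloor$. On $[0,\frac12]$ we have $0.19<\ph_0<0.54$. Near this interval we can thus define, with $e_\pm=e(\pm\ph)$,
\[
U_\pm=\frac{w_{\pm1}}{1-e_\pm},\qquad V_\pm=\frac{U_\pm'}{1-e_\pm},\qquad
Z_\pm=\frac{\pm w_{\pm1}'/(2\pi i)+\ph'U_\pm e_\pm}{e_\pm-1},
\]
\[
\hat x=x+\sum_\pm(U_\pm+\al V_\pm)(x)\zeta_\pm,\qquad\hat y=y+\sum_\pm Z_\pm(x)\zeta_\pm.
\]
Suppose $|\im y|\leq0.55R+1$. Then $\al$ and $|\zeta|$ are $O(\al^{0.675})$. So products of two of these quantities are $o(\al)$, and products of three are $o(\al^2)$. Moreover $\zeta_+\zeta_-=\al^3$. The map $g$ multiplies $\zeta_\pm$ by $e_\pm(X)e(\mp W_x)$. Using \eqref{four} and expanding all coefficients at $X$, we find
\begin{align*}
\hat X-\hat x&=\al+\sum_\pm\Big[\big(w_{\pm1}+U_\pm(e_\pm-1)\big)\zeta_\pm+\al\big(U_\pm'+V_\pm(e_\pm-1)\big)\zeta_\pm+p_\pm\zeta_\pm^2\Big]+o(\al^2),\\
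\hat Y-\hat y&=\ph(\hat X)+\sum_\pm\Big[Z_\pm(e_\pm-1)\mp\frac{w_{\pm1}'}{2\pi i}-\ph'U_\pm e_\pm\Big]\zeta_\pm+o(\al),
\end{align*}
where
\begin{equation}\label{p}
p_\pm=w_{\pm2}+U_\pm'w_{\pm1}-U_\pm e_\pm w_{\pm1}'.
\end{equation}
The terms linear in $\zeta_\pm$ vanish by definition, and $p_\pm(X)\zeta_\pm^2=p_\pm(\hat x)\al^3e(\pm2\hat y)+o(\al^2)$. Hence $\hat x_j$ and $\theta_j=2\hat y_j-j$ satisfy \eqref{rec} with
\[
\Delta=[0,\tfrac12],\qquad\Psi=2\Phi-x,\qquad\mu=\al^3,\qquad z_j^\pm=O(\al^{1.35}).
\]
If $(\hat u_j,\hat t_j+j)=\chi(\hat x_j,\hat y_j)$, then $I_j=2\hat u_j+\hat t_j+\frac12$.

Where $|\im y|\leq R/4$ we have $|\zeta|\leq\al^{9/8}$, so $\chi(\hat x,\hat y)=\chi(x,y)+o(1)$. This applies at $j=0$, because $\ph_0(0)$ is close to $\frac15$. So $I_0=v+\frac12+o(1)$, and $\mu e^{2\pi|\im I_0|}=O(\al^{3/2})$.

We show by induction on $j\leq j_1$ that $|\hat x_j-j\al|\leq2\al R$ and $|\im y_j|\leq0.55R$. If this holds before time $j$, then it holds at time $j$ with $3\al R$ and $0.55R+1$. Lemma \ref{passage} applies up to time $j$ and gives $\hat t_j=t+O(1)$ and $\hat u_j=u+O(1)$, uniformly in $j$. So \eqref{orbit} holds for $(\hat x_j,\hat y_j)$, and
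\begin{equation}\label{imy}
\im y_j=\ph_0(j\al)\im t+O(1).
\end{equation}
This closes the induction. If $|\im t|\leq R/2$, then $|\im y_j|\leq R/3$ and $|\zeta|\leq\al$, so \eqref{orbit} holds for $(x_j,y_j)$ too.

By \eqref{imy}, the hats can again be dropped at time $j_1$. By then $2\hat u_j+\hat t_j$ has changed by $o(1)$, and $\hat t_j$ has changed by the quantity \eqref{jump}. We write this quantity as $-2G(v)+o(1)$; the form of $G$ is checked below. Then $u$ has changed by $G(v)+o(1)=O(1)$.

\emph{Second half of the turn.} On $[\frac12,1.01]$ we have $|\ph_0|<0.23$. While $|\im y|\leq R/4+1$, \eqref{four} shows that $x_j$ and $\theta_j=y_j$ satisfy \eqref{rec} with
\[
\Delta=[\tfrac12,1.01],\qquad\Psi=\Phi,\qquad\mu=\al^{3/2},\qquad p_\pm=w_{\pm1},\qquad z_j^\pm=O(\al^{9/8}).
\]
Now $I_j$ is the coordinate $u$, whose imaginary part is $O(1)$ at time $j_1$. The same induction, started at $j_1$ and with $R/4$ in place of $0.55R$, gives \eqref{orbit} and \eqref{imy}. Between the times $j_1$ and $j_*$ the coordinate $u$ changes by $o(1)$, and we write the quantity \eqref{jump} as $F(u_*)+o(1)$. This gives \eqref{return}.

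\emph{The coefficients.} Let $x^1<x^2$ be the solutions of $\ph_0=\frac12$ in $[0,1]$, and $x^3<x^4$ those of $\ph_0=0$. Up to $O(\eta)$ they solve $\sin2\pi x=\frac9{10}$ and $\sin2\pi x=-\frac35$ respectively. By Cauchy's estimate,
\[
\dot\ph:=\partial_s\ph_s|_{s=0}=\sin2\pi x+c'(0)\cos2\pi x+O(\eta),\qquad|c'(0)|\leq2.
\]
We have $\Phi(x)/\al=\Phi_0(x)/\al+\sigma\int_0^x\dot\ph+O(\al)$, and in \eqref{jump} we may evaluate $p_\pm$ at $s=0$. So $F$ and $G$ have the stated form, with $\nu_i=2\int_0^{x^i}\dot\ph$ for $i=1,2$ and $\nu_i=\int_0^{x^i}\dot\ph$ for $i=3,4$. Integrating gives the last two equalities in \eqref{ideal}. The cosine contributes only $O(\eta)$, by symmetry.

Up to $O(\eta)$, $|\ph_0'|$ equals $\pi\sqrt{19}/15$ at $x^1,x^2$ and $8\pi/15$ at $x^3,x^4$. We have $w_1=b_+(0)+O(\eta)$ and $w_1',w_2=O(\eta)$. So at $x^1$ and $x^2$, formula \eqref{p} gives $p_+=-\frac{\pi i}2\ph_0'\,b_+(0)^2$ up to $C(B)\eta$. The first two equalities in \eqref{ideal} follow.
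\end{proof}

\subsection{Straightening the map}
Let $T(u,t)=(u,t+1)$, $\hat g=\chi g\chi^{-1}$ and
\[
\Pi(A)=\{|\im u|<A,\ |\re t|<A,\ |\im t|<R+A\}.
\]

\begin{lem}\label{fatou}
Fix $A\geq5$. There is a holomorphic map $\Theta=\Id+o(1)$ on $\Pi(A)$ which has constant Jacobian, commutes with $(u,t)\mapsto(u+1,t)$, and satisfies $\Theta\hat g=T\Theta$ where both sides are defined. It is holomorphic in $\sigma$. For real $\sigma$ it is real, and extends to an analytic diffeomorphism of $\R^2$ with constant Jacobian and the same commutation relations.
\end{lem}
\begin{proof}
On $\Pi(A+5)$ we have $|\im y|\leq R/4$, so \eqref{four} and \eqref{taylor} give $\hat g=T+O(\al^{1/8})$.

Consider a map $T+r$ on $\Pi(A')$, $A\leq A'\leq A+5$, with $r$ periodic in $u$. For $0<\re t<1$ put
\[
\kappa(u,t)=-\frac1{2i}\int_{-i(R+A')}^{i(R+A')}r(u,z)\cot\pi(z-t)\,dz.
\]
By the jump formula for Cauchy integrals, $\kappa$ extends to $\Pi(A')\cup T\Pi(A')$ and satisfies $\kappa\circ T-\kappa=-r$. Moving the path away from the pole gives $\kappa=O(R\delta^{-1}\sup|r|)$ when $A'$ is replaced by $A'-\delta$. We have
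\[
(\Id+\kappa)\circ(T+r)-T\circ(\Id+\kappa)=\kappa\circ(T+r)-\kappa\circ T.
\]
So if $R\delta^{-2}\sup|r|$ is small, conjugation by $\Id+\kappa$ leaves an error $O(R\delta^{-2}\sup|r|^2)$ on $\Pi(A'-4\delta)$.

We iterate, with $\delta=2^{-k-3}$ at step $k\geq0$. Since $R\al^{1/8}\to0$, the conjugacies converge on $\Pi(A+3)$ to a map $\Theta_1=\Id+O(R\al^{1/8})$ with $\Theta_1\hat g=T\Theta_1$.

The Jacobian $m$ of $\Theta_1^{-1}$ is $1+O(R\al^{1/8})$ on $\Pi(A+1)$. It is periodic in $u$, and also in $t$ because $\hat g$ preserves area. Put $\bar m(u)=\int_0^1m(u,t)\,dt$, $m_0=\int_0^1\bar m$ and
\[
\Theta_2(u,t)=\Big(\frac1{m_0}\int_0^u\bar m,\ \frac1{\bar m(u)}\int_0^tm(u,z)\,dz\Big).
\]
This map is $\Id+O(R^2\al^{1/8})$, commutes with integer translations, and has Jacobian $m/m_0$. Take $\Theta=\Theta_2\Theta_1$. Every step preserves reality and holomorphic dependence on $\sigma$.

For real $\sigma$, $\hat g$ increases $t$ by $1+o(1)$ everywhere on $\R^2$. So the region between $\{t=0\}$ and its image is a fundamental domain for $\hat g$. The map $\Theta$ sends it bijectively onto a fundamental domain for $T$. The equation $\Theta\hat g=T\Theta$ now defines the extension.
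\end{proof}

\subsection{The choice of the parameter}

\begin{lem}\label{select}
One can fix $B$, then $S$, then $\eta$ so that the following holds for every good family and every $\varkappa\in[1,8]$. There are real $\sigma_0,r$ with $|\sigma_0|+|r|\leq S$ such that, for $\sigma=\sigma_0+rs$ and $|s|\leq1$,
\[
|\cA_+(\sigma)|\leq1,\quad2|\cA_+(\sigma_0)|=\tfrac13,\quad\tfrac d{ds}\big|_{s=0}2|\cA_+(\sigma)|=1,\quad
\varkappa|\cB_+(\sigma)|\leq B^3,\quad B\leq\varkappa|\cB_+(\sigma_0)|\leq2B.
\]
The derivative is taken along real $s$.
\end{lem}
\begin{proof}
Suppose first that \eqref{ideal} holds exactly. With $\lambda_0=4/(5\pi)$ and $\lambda_1=\sqrt{19}/(5\pi)$ we can write
\[
\cA_+(\sigma)=2\gamma_0b\,e(\nu\sigma+\vartheta)\sin\pi(\lambda_0\sigma+\vartheta_0),\qquad
|\cB_+(\sigma)|=2\gamma_1b^2|\sin\pi(\lambda_1\sigma+\vartheta_1)|,
\]
the second formula for real $\sigma$. All the constants are real, and $\nu$ is bounded.

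For large $B$, the solutions of $2|\cA_+|=\frac13$ contain an arithmetic progression of step $1/\lambda_0$. Along it, $\lambda_1\sigma+\vartheta_1$ follows the irrational rotation by $\sqrt{19}/4$. The phases for which $\varkappa|\cB_+|\in[\frac54B,\frac74B]$ contain an interval whose length is bounded below in terms of $B$. So some point $\sigma_0$ of the progression has this property and satisfies $|\sigma_0|\leq S-2$, with $S$ depending only on $B$.

Let $1/r$ be the derivative of $2|\cA_+|$ at $\sigma_0$. Then $r=O(1/B)$, with an absolute constant. For $|s|\leq1$, Taylor's formula gives $|\cA_+(\sigma)|\leq\frac16+\frac12+O(1/B)\leq\frac34$. Also $\varkappa|\cB_+(\sigma)|=O(B^2)\leq B^3/2$. This fixes $B$ and $S$.

The exact data range over a compact set, $\sigma_0$ is a simple root of $2|\cA_+|=\frac13$, and all the inequalities hold with a margin. The conclusion therefore persists under errors $C(B)\eta$, if $\eta$ is small enough.
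\end{proof}

\subsection{Proof of Lemma \ref{crucial}}
The function $G$ is bounded on $|\im v|\leq R+2$ by a constant $C_0$, uniformly in $|\sigma|\leq S$. Put $A=3(C_0+5)$. We apply Lemma \ref{turn} with $A+1$, and Lemma \ref{fatou} with a constant so large that
\[
T^{-j_*}\,\Theta\,\chi\,E_1^{-1}g^{j_*}\chi^{-1}\,\Theta^{-1}
\]
is defined on $\Pi(A)\cap\{|\re t|<1\}$. This map commutes with the unit translations in $u$ and $t$, so it extends to all values of $\re t$. In the coordinates $(u,v)$ we write it as $T_{\mathbf n}\tilde g$. Then $\tilde g$ preserves $du\wedge dv$ and commutes with integer translations. By \eqref{return}, and because $\tilde\al=o(1)$, the map $\tilde g(u,v)=(X,Y)$ satisfies
\begin{equation}\label{new}
X=u+G(v)+o(1),\qquad Y=v+\tilde\beta+F(X)+o(1)
\end{equation}
for $|\im u|<C_0+5$ and $|\im v|<R+2$.

For real $\sigma$ put $\Lambda(u,v)=\chi^{-1}\Theta^{-1}(u,v-2u)$. Item (1) holds by construction.

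Next we find the generating function of $\tilde g$. For fixed $v$, the map $u\mapsto X$ is $o(1)$-close to a translation. So $X-u$ and $Y-v$ are holomorphic periodic functions of $(X,v)$ on $|\im X|<2$, $|\im v|<R+2$. Preservation of area reads $\partial_X(X-u)=-\partial_v(Y-v)$. Hence the $v$-mean $\al^*$ of $X-u$ does not depend on $X$. Let $\tilde\ph(X)$ be the $v$-mean of $Y-v$, and let $\tilde W$ be the $v$-primitive of $X-u-\al^*$ with zero mean. Then $\tilde g$ has the form \eqref{gen} with data $\al^*,\tilde\ph,\tilde W$.

We compute the flux for real $\sigma$ by Lemma \ref{flux}. The constant Jacobian of $\Lambda$ equals $\langle E_2g^{-2},g\rangle=-\al$. Therefore
\[
\langle T_{\mathbf n}\tilde g,E_2\rangle=\frac{\langle E_1^{-1},g\rangle}{-\al}=\frac\beta\al,\qquad
\langle E_1,T_{\mathbf n}\tilde g\rangle=\frac{\langle E_2g^{-2},E_1^{-1}\rangle}{-\al}=\frac{2\beta-1}\al.
\]
So $\tilde g$ has flux $(\tilde\al,\tilde\beta)$. By analyticity the same is true for complex $\sigma$.

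By \eqref{new}, $\tilde\ph=\tilde\beta+F+o(1)$ and $\partial_v\tilde W=G+o(1)$. We also have $R(\tilde\al)\leq R+1$. Apply Lemma \ref{select} with $\varkappa=(\al/\tilde\al)^{3/2}$, and put $\iota(s)=\al(\sigma_0+rs)$. Finally, translate $u$ by a constant in $[0,1]$ so that $F$ becomes $\frac13\sin2\pi u$ at $\sigma_0$, and change $\Lambda$ accordingly. For small $\varepsilon$ we obtain a good family $(\tilde g_s)$, with $\tilde b_\pm(s)=\varkappa\cB_\pm(\sigma_0+rs)$.

Item (4) follows from \eqref{G1} and $\iota(s)=O(\al)$. Item (2) holds because $g$ increases $x$ by $\al(1+o(1))$ and increases $t\circ\Lambda^{-1}$ by $1$. For (3), we use $g\Lambda=\Lambda E_2$ and \eqref{orbit}. They show that $\Lambda$ extends holomorphically to
\[
\{|\im u|<1,\ |\im t|<R/3,\ 0.0005<\al\re t<1.0095\}
\]
and satisfies \eqref{C0} there. Cauchy's estimates, on discs of radius $1$ in $u$ and $R/3$ in $t$, give $\partial_vy=\ph(\al t)+O(1/R)$ and the other bounds in \eqref{C1}. \qed

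\section{Proof of the main theorem}

Theorem \ref{main} will follow from Theorem \ref{harper} and the next proposition.

\begin{prop}\label{bad}
For all $0<\eta\leq10^{-3}$ and $\varepsilon>0$, some admissible vector is badly approximable.
\end{prop}

\subsection{Proof of Theorem \ref{harper}}
Let $(\al_0,\beta_0)$ be admissible. The lifts of \eqref{KH} with $a=\frac13+s$ form a good family. Applying Lemma \ref{crucial} repeatedly gives good families with flux $(\al_n,\beta_n)$, and affine maps $\iota_n$. By compactness there are $s_n\in[-\frac12,\frac12]$ with $s_n=\iota_n(s_{n+1})$ for all $n$. From now on $g_n$ denotes the map of the $n$-th family at $s_n$, and $\Lambda_n$ is the change of coordinates from level $n+1$ to level $n$. Let $f$ be the torus map induced by $g_0$.

The maps $g_0,E_1,E_2$ define an action of $\Gamma=\Z^3$ on $\R^2$. We transport it to level $n$ by $\Lambda_0\cdots\Lambda_{n-1}$. By Lemma \ref{crucial}(1), some basis of $\Gamma$ acts there as $g_n,E_1,E_2$. Let $\rho_n:\Gamma\to\R^2$ be the homomorphism sending this basis to $(\al_n,\beta_n)$, $(1,0)$, $(0,1)$. Checking on generators, we get
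\[
\rho_n=L_n\rho_{n+1},\qquad L_n(u,v)=(\al_nt,\ u+\beta_nt),\quad t=v-2u.
\]
We use the norm $\|(x,y)\|=K|x|+|y|$, where the constant $K\geq10$ is such that $|\partial_uy|\leq K/2$ in \eqref{C1}. For small $\varepsilon$, on the strip $0.001\leq\al_nt\leq1.009$ we have
\begin{equation}\label{contr}
\|D\Lambda_n\|\leq\tfrac23,\qquad\|L_n\|\leq0.22,\qquad\|\Lambda_n(u,v)-L_n(u,v)\|=O(1/\al_n).
\end{equation}

\emph{Minimality.} Let $d_n$ be the supremum of $\dist(z,\Gamma z')$ over all points $z,z'$ at level $n$. Since $\Gamma$ contains the integer translations, $d_n\leq K+1$, and it suffices to consider $z\in\mathcal S$. Every orbit at level $n+1$ is at distance at most $d_{n+1}$ from $\Lambda_n^{-1}z$. Lemma \ref{crucial}(2) and \eqref{contr} give $d_n\leq\frac23d_{n+1}$. Hence $d_0=0$, and $f$ is minimal.

\emph{Semi-conjugacy.} Put $D_n(k)=\sup_z\|g_n^k(z)-z-k(\al_n,\beta_n)\|$. Again it suffices to consider $z\in\mathcal S$. Choose $k'$ so that $\gamma=E_1^{-k'}g_n^k$ maps $z$ into $\mathcal S$. Then $0\leq k'\leq2\al_nk+1$, so $k'<k$ if $k\geq2$. At level $n+1$, $\gamma$ acts as $g_{n+1}^{k'}$ followed by an integer translation. Applying \eqref{contr} at $\Lambda_n^{-1}z$ and $\Lambda_n^{-1}\gamma z$, we get
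\[
D_n(k)\leq0.22\max_{0\leq k'<k}D_{n+1}(k')+O(1/\al_n)\qquad(k\geq2).
\]
Also $D_n(0)=0$ and $D_n(1)=O(1)$. Therefore $D_0(k)=O(\sum_n0.22^n/\al_n)$, and the series converges because $\al_n\geq4^{-n}\al_0$. Lemma \ref{semi} gives a semi-conjugacy $h$. Its lift $\tilde h$ satisfies
\begin{equation}\label{equiv}
\tilde h(\gamma z)=\tilde h(z)+\rho_0(\gamma)\qquad(\gamma\in\Gamma).
\end{equation}

\emph{Non-injectivity.} Let $M$ be an integer which is large compared with the constants in \eqref{C0}, and assume $3M\varepsilon\leq0.001$. Let $\gamma_N\in\Gamma$ be the element acting at level $N$ as the translation by $(0,M2^N)$. By \eqref{contr}, $\|\rho_0(\gamma_N)\|\leq M\,0.44^N\to0$.

We claim that at each level $n\leq N$ some point has a displacement $(\xi_n,\upsilon_n)$ under $\gamma_N$ with
\[
|\xi_n|\leq1,\qquad|\upsilon_n-M2^n|\leq M/2.
\]
This is clear for $n=N$. Suppose that $(u,v)$ is such a point at level $n+1$. Then so is $(u,v+j)$ for every integer $j$. The displacement of the coordinate $t$ is $\ell=\upsilon_{n+1}-2\xi_{n+1}$. Since $\al_n\leq2^{-n}\varepsilon$, we have $0<\al_n\ell\leq3M\varepsilon\leq0.001$. Consider
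\[
H(t)=\int_t^{t+\ell}\ph(\al_nt')\,dt',
\]
where $\ph$ belongs to $g_n$. By Lemma \ref{crucial}(4), $H(t)<\ell/2$ when $\al_nt$ is near $0.01$, and $H(t)>\ell/2$ when $\al_nt$ is near $\frac14$. Also $|H(t+1)-H(t)|\leq2$. So we can choose $j$ such that $\al_nt$ lies in this range and $|H(t)-\ell/2|\leq2$. By \eqref{C0}, the image of this point under $\Lambda_n$ has displacement
\[
\xi_n=\al_n\ell+O(\al_n),\qquad\upsilon_n=\xi_{n+1}+H(t)+O(1)=\upsilon_{n+1}/2+O(1).
\]
This proves the claim, since $M/4+O(1)\leq M/2$.

At level $0$ we obtain points $z_N$ with $\|\gamma_Nz_N-z_N\|\geq M/2$. By \eqref{equiv}, $\tilde h(\gamma_Nz_N)-\tilde h(z_N)\to0$. If $h$ were injective, it would be a homeomorphism and $\tilde h^{-1}$ would be uniformly continuous. This is a contradiction. \qed

\subsection{Proof of Proposition \ref{bad}}
The notation of this subsection is independent of Section 3.

\emph{Step 1: a Cantor set of admissible vectors.} Fix an integer $N\geq1/\eta$, and then a large integer $n_0$. Put $Q_n=5N3^{n+n_0}$. Given integers $0\leq i_n<3^{n+n_0}$, put $p_n=Q_n/5+i_n$ and solve
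\begin{equation}\label{inv}
(\al_n,\beta_n)=\frac{(1,\ p_n+\al_{n+1})}{Q_n+2\al_{n+1}-\beta_{n+1}}\qquad(n\geq0).
\end{equation}
The right-hand sides are uniform contractions of $[0,\frac14]^2$, so there is a unique solution in this square. It satisfies \eqref{JP}. For large $n_0$ it is admissible, and all the products $\prod_{r\leq n}\al_rQ_r$ lie in $[\frac34,\frac43]$.

Write each $i_n$ with $n+n_0$ ternary digits, the leading digit first, and concatenate. This identifies $(i_n)$ with a point $\xi\in\{0,1,2\}^{\mathbb N}$. A cylinder $J$ fixes $i_0,\dots,i_{n-1}$ and restricts $i_n$ to $\lambda\geq3$ consecutive values. We call $n$ its \emph{level} and $\lambda$ its \emph{width}.

Put $\omega_n=(\al_n,\beta_n,1)$ and $\omega=\omega_0$; these are continuous functions of $\xi$. For $k\in\Z^3\setminus\{0\}$ define $k^{(0)}=k$, and obtain $k^{(n+1)}$ from $k^{(n)}$ by the unimodular substitution
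\[
(k_1,k_2,k_3)\mapsto(k_2+2k_3,\ -k_3,\ k_1+p_nk_2+Q_nk_3).
\]
By \eqref{inv}, the functions $f_n=k^{(n)}\cdot\omega_n$ satisfy $f_n=\al_nf_{n+1}$.

We say that $k$ is \emph{regular} on a cylinder of level $n$ if $k_2^{(n)}\neq0$ and $-k_3^{(n)}/k_2^{(n)}\in[\frac16,\frac14]$. In that case $|k_2^{(n+1)}/k_2^{(n)}|\in[\frac16,\frac14]$ and $|k_1^{(n+1)}|\leq|k_2^{(n)}|$. Hence
\begin{equation}\label{lin}
|f_{n+1}/k_2^{(n)}-(i_n-z_n)|\leq\tfrac1{10},
\end{equation}
where $z_n$ depends only on $k$ and $i_0,\dots,i_{n-1}$. Suppose in addition that
\begin{equation}\label{small}
|f_{n+1}(\xi)|\leq|k_2^{(n)}|/1000 .
\end{equation}
Then \eqref{lin} determines $i_n$. Moreover $|k_3^{(n+1)}+k_2^{(n+1)}/5|\leq|k_2^{(n+1)}|/30$, so $k$ is regular at level $n+1$ along $\xi$.

\emph{Step 2: sublevel sets.} Let $k$ be regular on a cylinder $J$ of level $n$ and width $\lambda$. For $\delta\leq\frac14$ let
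\[
E(\delta)=\{\xi\in J:\ |k\cdot\omega(\xi)|\leq\delta\sup\nolimits_J|k\cdot\omega|\}.
\]
On $E(\delta)$ we have $|f_{n+1}|\leq2\delta\sup_J|f_{n+1}|$. By \eqref{lin}, the oscillation of $f_{n+1}$ on $J$ is at most $\lambda|k_2^{(n)}|$. Therefore
\begin{equation}\label{onE}
|f_{n+1}|\leq4\delta\lambda|k_2^{(n)}|\quad\text{on }E(\delta).
\end{equation}

Put $\delta_L=3.1^{-L}/(24000N)$. \emph{We claim that $E(\delta_L)$ meets at most two of the $3^L$ cylinders lying $L$ generations below $J$.} Let these cylinders have level $n'$ and width $\lambda'$. Put $e_n=4\delta_L\lambda$ and $e_{r+1}=12Q_{r+1}e_r$. Since $n'-n\leq1+L/n_0$ and $n_0$ is large,
\[
e_{n'}=4\delta_L\lambda'\,3^L(60N)^{n'-n}\leq\lambda'/100.
\]
Consequently $e_r\leq1/1000$ for $r<n'$. By induction, using \eqref{onE} and \eqref{small}, the following holds on $E(\delta_L)$ for $n\leq r\leq n'$: the digits before $i_r$ are determined, $k$ is regular at level $r$, and $|f_{r+1}|\leq e_r|k_2^{(r)}|$. By \eqref{lin}, $i_{n'}$ lies in an interval shorter than $\lambda'$. This proves the claim.

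Taking $L=2$, we see that every child $J'$ of $J$ satisfies
\begin{equation}\label{doubling}
\sup\nolimits_{J'}|k\cdot\omega|\geq\delta_2\sup\nolimits_J|k\cdot\omega|.
\end{equation}

\emph{Step 3: dangerous vectors.} Below, $C$ denotes constants depending only on $N$ and $n_0$. We fix a large $D_0$, and then a small $c>0$. Write $|k|=(k_1^2+k_2^2)^{1/2}$. Call $k$ \emph{dangerous} for $\xi$ if $|k|>0$ and $|k\cdot\omega(\xi)|\leq c|k|^{-2}$. We must find a point $\xi$ with no dangerous vector.

Let $k$ be dangerous for $\xi$. For cylinders $J\ni\xi$ put
\[
D(J)=c^{-1}|k|^2\sup\nolimits_J|k\cdot\omega|,\qquad Y(J)=c^{-1}|k|^3\diam\omega(J).
\]
Note that $D\leq Y+1$ and $Y\leq|k|^3/c$. \emph{We claim that there is a cylinder $J\ni\xi$ on which $k$ is regular and}
\begin{equation}\label{stop}
\max(D_0,Y(J)^{1/6})\leq D(J)\leq C\max(D_0,Y(J)^{1/6}).
\end{equation}

Suppose that $|f_n(\xi)|\leq\frac1{100}$, and write $k^{(n)}=(l_1,l_2,l_3)$. Then $(l_1,l_2)\neq0$. If $|l_1|\leq Q_n|l_2|/100$, then $|l_3+l_2/5|\leq|l_2|/30$, so $k$ is regular at level $n$. Otherwise $|l_2|<100|l_1|/Q_n$ and $|l_3|\leq\frac1{100}+27|l_1|/Q_n$. As $l_3$ is an integer, $|l_3|\leq28|l_1|/Q_n$. It follows in this case that $|k^{(n+1)}|\leq Q_n^{-3/4}|k^{(n)}|$.

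Hence there is a first $m$ at which $k$ is regular or $|f_m(\xi)|>\frac1{100}$, and $|k|\geq\prod_{n\leq m-2}Q_n^{3/4}$. Since $Q_n$ grows geometrically, $P:=\prod_{n<m}Q_n\leq C|k|^{3/2}$. Thus $|f_m(\xi)|\leq2Pc|k|^{-2}\leq\frac1{100}$, and $k$ is regular at level $m$.

Let $J_*\ni\xi$ be the cylinder fixing exactly $i_0,\dots,i_{m-1}$. By \eqref{lin} and $|k_2^{(m)}|\geq1$, we have $\sup_{J_*}|k\cdot\omega|\geq1/(20NP)$. For small $c$ this gives
\[
D(J_*)\geq|k|^{1/2}/(Cc)\geq\max(D_0,Y(J_*)^{1/6}).
\]
Descend from $J_*$ through the cylinders containing $\xi$. Let $J$ be the last one before the left inequality in \eqref{stop} first fails. It exists because the limit of $D$ is at most $1$. Regularity persists during the descent: at a cylinder of width $3$ with $D\geq D_0$, \eqref{onE} implies \eqref{small}. The right inequality in \eqref{stop} follows from \eqref{doubling}, applied to the next cylinder. The claim is proved.

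Since $Y\geq D_0-1$, \eqref{stop} also gives
\begin{equation}\label{DY}
D(J)^2/Y(J)\leq CD_0 .
\end{equation}

\emph{Step 4: counting.} For each $\xi$ which has a dangerous vector, choose one with $|k|$ minimal. This vector is primitive. Attach to $\xi$ the cylinder $J$ of Step 3 and the integer $L$ with $\delta_L^{-1}\leq D(J)<\delta_{L+1}^{-1}$. Then $\xi$ lies in the set $E(\delta_L)$ of $k$ and $J$. Also $L\geq L_0$, where $L_0\to\infty$ as $D_0\to\infty$.

Fix $J$ and $L$, and put $D=\delta_L^{-1}$. Since $D(J)-1\leq Y(J)\leq D(J)^6$, the norms of the corresponding vectors $k$ lie in at most $CL$ ranges $[K,2K)$. \emph{We claim that each range contains at most $CD^{2/3}$ of these vectors.}

All of them satisfy $|k\cdot\omega|\leq X:=CcD/K^2$ on $J$. Let $\mathbf e$ be the unit vector along a chord of $\omega(J)$ of maximal length. Let $\mathbf e^\perp$ be a unit vector orthogonal to it, also with third coordinate $0$. Then $\det(\omega,\mathbf e,\mathbf e^\perp)=\pm1$, $|k\cdot\mathbf e|\leq2X/\diam\omega(J)$ and $|k\cdot\mathbf e^\perp|\leq2K$. By \eqref{DY}, the determinant of any three of our vectors has absolute value at most
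\[
CX^2K/\diam\omega(J)\leq CcD_0<1.
\]
So they are all orthogonal to one primitive vector $w\in\Z^3$.

If they are all parallel, there are at most two. Otherwise choose $k,k'$ among them so that $k\times k'=qw$ with $q\geq1$ maximal. By maximality, all of them lie in the parallelogram $[-1,1]k+[-1,1]k'$, so there are at most $9q$. From $\omega\times(k\times k')=(k'\cdot\omega)k-(k\cdot\omega)k'$ we get, on $J$,
\[
|w_3|\leq4K^2/q,\qquad|w-w_3\omega|\leq4KX/q.
\]

If $w_3=0$, then $q\leq4KX=CcD/K\leq CD^{2/3}$, because $cD\leq CK^3$.

If $w_3\neq0$, apply Minkowski's theorem to the lattice $\{l_1w_1+l_2w_2\equiv0\bmod w_3\}\subset\Z^2$. It gives an integer vector $l$ orthogonal to $w$ with $0<|l|\leq2|w_3|^{1/2}\leq4K/\sqrt q$. On $J$ we have
\[
|l|^2\,|l\cdot\omega|\leq|l|^3\,|w-w_3\omega|/|w_3|\leq CcD\,q^{-3/2}.
\]
If $q$ exceeded a suitable multiple of $D^{2/3}$, then $l$ would be dangerous for every point of $J$, with $|l|<K$. This contradicts the minimality of $|k|$, and the claim follows.

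By Step 2, the points $\xi$ attached to $(J,L)$ are therefore covered by at most $CL\,3.1^{2L/3}\leq C\,2.2^L$ cylinders lying $L$ generations below $J$. We remove all these cylinders, for all $J$ and $L$.

\emph{Step 5: some point survives.} Let $M_j$ be the number of cylinders of generation $j$ which are not contained in a removed cylinder. Then $M_0=1$. We show by induction that $M_j\geq2.5M_{j-1}$. If a child of a surviving cylinder is removed, then the cylinder $J$ responsible for it is also a survivor. Hence
\[
M_j\geq3M_{j-1}-C\sum_{L_0\leq L\leq j}2.2^LM_{j-L}\geq\Big(3-C\sum_{L\geq L_0}2.2^L\,2.5^{1-L}\Big)M_{j-1}\geq2.5M_{j-1},
\]
provided $D_0$ is large. By compactness some $\xi$ lies in no removed cylinder. It has no dangerous vector, so its $(\al_0,\beta_0)$ is badly approximable. \qed

\subsection{Proof of Theorem \ref{main}}
For $d=2$, take $\rho$ from Proposition \ref{bad} and $f,h$ from Theorem \ref{harper}. The map $f$ is a composition of two analytic shears, so it preserves area. By Lemma \ref{semi}(2), it is not conjugate to a translation.

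For $d\geq3$, consider $f\times T_\gamma$ with $\gamma\in\R^{d-2}$. For almost every $\gamma$, the vector $(\rho,\gamma)$ is Diophantine with every exponent $\tau>d$. Indeed, the integer vectors $(k,l)\in\Z^2\times\Z^{d-2}$ with $l\neq0$ are handled by the Borel--Cantelli lemma, and those with $l=0$ by the choice of $\rho$.

The map $f$ has countably many eigenvalues in $L^2(\T^2)$. So for almost every $\gamma$, no number $e(l\cdot\gamma)$ with $l\neq0$ is an eigenvalue. For such $\gamma$ the product is minimal. To see this, let $\mathcal M$ be a minimal set. It projects onto $\T^2$, and its fibres are cosets of the closed group of translations of $\T^{d-2}$ which preserve it. If this group were proper, it would be annihilated by some $l\neq0$. Then $z\mapsto e(l\cdot w)$, for $(z,w)\in\mathcal M$, would be a continuous eigenfunction of $f$ with eigenvalue $e(l\cdot\gamma)$. Hence $\mathcal M=\T^d$.

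The map $h\times\Id$ is a non-injective semi-conjugacy to $T_{(\rho,\gamma)}$, so Lemma \ref{semi}(2) applies again.

Finally, since $\T^d$ is connected, every positive iterate of an example is minimal. It has the same non-injective semi-conjugacy, and its rotation vector has the same Diophantine exponents. The rotation vectors of these iterates are dense in $\T^d$. \qed

\end{document}
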